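\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=cyan]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{set}[thm]{Setting}
\newtheorem{notat}[thm]{Notation}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
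\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}

\title{On complete intersections and the slopes of the normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^N$ be a smooth complex variety of codimension $c$, and let $\mu_1,\ldots,\mu_c$ be the Harder--Narasimhan slopes of its normal bundle, normalized so that $\cO_X(1)$ has slope one. We show that $\deg X\geq\mu_1\cdots\mu_c$ and that, when $\dim X\geq2$, equality holds if and only if $X$ is a complete intersection. The codimension is arbitrary, and the normal bundle is not assumed to decompose. As a consequence, Bogomolov's inequality is strict for a semistable normal bundle unless $X$ is a complete intersection. The equations of $X$ are obtained one at a time, by successive approximations of its coordinate ring.
\end{abstract}

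\maketitle

\section{Introduction}

Let $I$ be a homogeneous prime ideal of $R=\CC[x_0,\ldots,x_N]$ defining a smooth variety $X\subset\PP^N$ of dimension $n\geq 1$ and codimension $c\geq 1$. The conormal module $I/I^2$ determines a vector bundle on $X$, whose dual is the \textit{normal bundle} $\cN$. If $X$ is a complete intersection of hypersurfaces of degrees $d_1,\ldots,d_c$, then $\cN\cong\bigoplus\cO_X(d_i)$ and $\deg X=d_1\cdots d_c$. In the other direction, a theorem of Ferrand and Vasconcelos \cite{Fe,Va} shows that $X$ is a complete intersection whenever the \textit{module} $I/I^2$ is free. The bundle $\cN$ carries less information, since it does not see the vertex of the cone over $X$. It is a long-standing problem to recognize complete intersections from $\cN$ alone, motivated in part by Hartshorne's conjecture on varieties of small codimension \cite{Ha74}.

Several answers are known when $\cN$ is a direct sum of line bundles. A criterion of Faltings \cite{Fa} shows that $X$ is a complete intersection if the summands have the form $\cO_X(d_i)$ and $c\leq n$. Arbitrary summands were treated by Schneider for $c<n$ (see \cite{Ba}), and by Basili and Peskine \cite{BP} for surfaces in $\PP^4$. B\u{a}descu \cite{Ba} treated the case $c=n\geq3$ when $X$ is simply connected and $\cO_X(1)$ is not divisible. These results have two assumptions in common: the codimension is at most the dimension, and a splitting of $\cN$ is given in advance.

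In this paper we remove both assumptions, and show that in dimension at least two the problem has a numerical answer. Every vector bundle has a canonical filtration with semistable quotients, its Harder--Narasimhan filtration. Write $\mu_1\leq\cdots\leq\mu_c$ for the slopes of these quotients in the case of $\cN$, each repeated according to its rank and normalized so that $\cO_X(d)$ has slope $d$. These rational numbers are defined for every $X$, and they are the degrees of the equations when $X$ is a complete intersection. Let $H$ denote the hyperplane class. Our main result combines Theorems \ref{inequality} and \ref{main}.

\begin{thmx}\label{A}
Let $X\subset\PP^N$ be a smooth connected complex variety of dimension $n\geq1$ and codimension $c\geq1$. Then
$$\deg X\geq\mu_1\cdots\mu_c.$$
Moreover, if $n\geq2$, the following are equivalent.
\begin{enumerate}
\item[{\rm(a)}] $X$ is a complete intersection.
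\item[{\rm(b)}] $\deg X=\mu_1\cdots\mu_c$.
\item[{\rm(c)}] $\big(c_1(\cN)^2-2c_2(\cN)\big)\cdot H^{n-2}=(\mu_1^2+\cdots+\mu_c^2)\deg X$.
\end{enumerate}
\end{thmx}

Notice that the slopes are not assumed to be integers, and that $X$ is not assumed to be linearly normal, subcanonical, or simply connected.

Recall that a semistable bundle $\cF$ of rank $r$ satisfies Bogomolov's inequality $\Delta(\cF)\cdot H^{n-2}\geq0$, where $\Delta(\cF)=2rc_2(\cF)-(r-1)c_1(\cF)^2$. In general many bundles attain equality, for instance those coming from unitary representations of $\pi_1(X)$. With Theorem \ref{A} we determine when a normal bundle does. The following is proved in Theorem \ref{bogomolov}.

\begin{thmx}\label{B}
With the assumptions of Theorem \ref{A}, let $n\geq2$.
\begin{enumerate}
\item[{\rm(a)}] If $\cN$ is semistable, then either $\Delta(\cN)\cdot H^{n-2}>0$, or $X$ is a complete intersection of hypersurfaces of a single degree.
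\item[{\rm(b)}] More generally, if $\cN$ is a direct sum of semistable bundles, each attaining equality in Bogomolov's inequality, then $X$ is a complete intersection.
\end{enumerate}
\end{thmx}

Since line bundles have $\Delta=0$, part (b) contains the splitting criteria recalled above for $n\geq 2$. We are not aware of an earlier numerical characterization of complete intersections by the normal bundle in arbitrary codimension.

The inequality in Theorem \ref{A} is obtained by counting forms according to their order of vanishing along $X$, a method familiar from the work of Hartshorne \cite{Ha68} and Bost \cite{Bo} on formal neighborhoods. In the case of equality, a theorem of Bando and Siu \cite{BS} shows that, on a surface section, $\cN$ is filtered by projectively flat bundles. We use the Weyl algebra to show that these bundles are sums of line bundles $\cO(d)$. We then factor the map $R\to R/I$ into a sequence of epimorphisms
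$$R=A_0\twoheadrightarrow A_1\twoheadrightarrow\cdots\twoheadrightarrow A_c=R/I$$
of Cohen--Macaulay domains, each with kernel a prime ideal of height one. Successive approximations of this kind are used for Rees algebras by Madsen \cite{Ma} and by Costantini, Price, and Weaver \cite{CPW}. Their advantage here is that the obstructions to finding the next equation, which need not lie in negative degree over $R$, do so over $A_j$, where Kodaira vanishing removes them.

The paper is arranged as follows. Section \ref{sec:prelim} collects the required facts on semistable and projectively flat bundles. In Section \ref{sec:bound} we prove the inequality and describe the normal bundle when it is an equality. Section \ref{sec:flat} constructs the equations of $X$ from this description. We complete the proofs of Theorems \ref{A} and \ref{B} in Section \ref{sec:criteria}, and close with examples and questions in Section \ref{sec:examples}.

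\section{Preliminaries}\label{sec:prelim}

Throughout, $X\subset\PP^N$ is a smooth connected complex variety of dimension $n\geq1$, codimension $c=N-n\geq1$, and degree $\delta$. We write $\cI$ for its ideal sheaf and $\cC=\cI/\cI^2=\cN^\vee$ for its conormal bundle, so that $\cI^k/\cI^{k+1}\cong S^k\cC$. We use GAGA to pass between algebraic and analytic coherent sheaves on projective schemes. We set $u_+=\max\{u,0\}$ for $u\in\RR$, and $|\alpha|=\sum\alpha_i$ for $\alpha\in\NN^e$. If $\nu\in\RR^e$ has positive entries and $p\geq1$, then
\begin{equation}\label{dirichlet}
\int_{\RR^e_{\geq0}}\frac{(u-y\cdot\nu)_+^p}{p!}\,dy=\frac{u_+^{p+e}}{(p+e)!\,\nu_1\cdots\nu_e}.
\end{equation}

\subsection{Slopes and sections}

The \textit{slope} of a nonzero torsion-free sheaf $\cF$ on $X$ is
$$\mu(\cF)=\frac{c_1(\cF)\cdot H^{n-1}}{\delta\rank\cF}.$$
We normalize slopes in the same way on smooth subvarieties of $X$, so that $\mu(\cF(t))=\mu(\cF)+t$ always. Stability and semistability refer to this slope. The \textit{slopes of a filtration} are the slopes of its quotients, each listed as many times as the rank of the quotient.

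\begin{thm}[{\cite[3.1.4, 3.2.10, 7.2.1]{HL}}]\label{MR}
The following hold.
\begin{itemize}
\item[{\rm(a)}] {\rm(Mehta--Ramanathan)} If $n\geq2$ and $\cF$ is semistable, then so is its restriction to a general member of $|mH|$, for every $m\gg0$.
\item[{\rm(b)}] Tensor products and symmetric powers of semistable bundles on a smooth complex projective curve are semistable.
\end{itemize}
\end{thm}

The next lemma is a variant of the Le Potier--Simpson estimate \cite[3.3.1]{HL}. It is important for us that the constant $b$ does not depend on the rank.

\begin{lemma}\label{sections}
Let $X=Z_0\supset Z_1\supset\cdots\supset Z_{n-1}=C$ be smooth connected varieties, where $Z_i$ is cut out of $Z_{i-1}$ by a hypersurface of degree $m_i$. Put $b=1+\sum m_i$. Let $\cF$ be a vector bundle on $X$ such that $\cF|_C$ has a filtration with semistable quotients and slopes $s_1,\ldots,s_r$. Then
$$h^0(\cF)\leq\frac{\delta}{n!}\sum_{i=1}^r(s_i+b)_+^n.$$
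\end{lemma}

\begin{proof}
Write $m=(m_1,\ldots,m_{n-1})$ and $\delta'=\deg C=\delta m_1\cdots m_{n-1}$. Filtering sections by their order of vanishing along $Z_1,Z_2,\ldots$ in turn gives
$$h^0(\cF)\leq\sum_{a\in\NN^{n-1}}h^0\big(\cF(-a\cdot m)|_C\big).$$
A semistable bundle on $C$ of slope $s$ has no nonzero sections if $s<0$. If $s\geq0$, twisting down by $\lfloor\delta's\rfloor+1$ points shows that its $h^0$ is at most $\delta'(s+1)$ times its rank. Hence
$$h^0(\cF)\leq\delta'\sum_{i=1}^r\sum_a(s_i+1-a\cdot m)_+.$$
For $y\in a+[0,1]^{n-1}$ we have $s_i+1-a\cdot m\leq s_i+b-y\cdot m$. The claim now follows from (\ref{dirichlet}) with $p=1$.
\end{proof}

\subsection{Bogomolov's inequality}

Let $n\geq2$. By the Hodge index theorem, a torsion-free sheaf $\cG$ of rank $r$ satisfies
\begin{equation}\label{hodge}
c_1(\cG)^2\cdot H^{n-2}\leq\delta r^2\mu(\cG)^2,
\end{equation}
with equality if and only if $c_1(\cG)$ is a multiple of $H$ in $H^2(X,\RR)$. Its discriminant is $\Delta(\cG)=c_1(\cG)^2-2r\ch_2(\cG)$, where $2\ch_2=c_1^2-2c_2$.

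\begin{thm}\label{BogThm}
Let $n\geq2$ and let $\cG$ be a semistable torsion-free sheaf of rank $r$ on $X$.
\begin{itemize}
\item[{\rm(a)}] {\rm(Bogomolov, \cite[7.3.1]{HL})} One has $\Delta(\cG)\cdot H^{n-2}\geq0$.
\item[{\rm(b)}] {\rm(\cite[Thm.~3, Cor.~3]{BS})} If equality holds and $\cG$ is stable and reflexive, then $\cG$ is locally free and has a Hermitian metric whose curvature is $\theta\cdot\id$ for a $(1,1)$-form $\theta$.
\item[{\rm(c)}] {\rm(\cite{JR,GKP}, building on \cite{Si})} If equality holds and $\cG$ is locally free, then $\cG$ is projectively flat. That is, $\PP(\cG)$ is the bundle associated to a representation $\pi_1(X)\to\mathrm{PGL}_r(\CC)$.
\end{itemize}
\end{thm}

Part (c) is needed only for Theorem \ref{B}.

\subsection{Flat bundles}

Let $\omega=\frac{i}{2\pi}\partial\bar\partial\log|x|^2$ be the Fubini--Study form, which represents $H$.

\begin{defn}
A vector bundle $V$ on $X$ is \textit{$H$-flat} if it has a Hermitian metric whose curvature $\Theta$ satisfies $\frac{i}{2\pi}\Theta=s\,\omega\cdot\id$ for some $s\in\RR$. In this case $s=\mu(V)$.
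\end{defn}

This class contains the bundles $\cO_X(t)$. It is closed under duals, tensor products, symmetric powers, and restriction to smooth subvarieties. On a curve, an $H$-flat bundle is Hermite--Einstein and hence semistable \cite[Ch.~V]{Ko}. If $V$ has a metric with curvature $\theta\cdot\id$ and $c_1(V)$ is a real multiple of $H$, then $V$ is $H$-flat, as one sees by rescaling the metric using the $\partial\bar\partial$-lemma.

On a surface, the cohomology of such bundles is controlled uniformly.

\begin{lemma}\label{uniform}
Let $n=2$. There is a constant $\kappa>0$, depending only on $X\subset\PP^N$, such that the following hold for every $H$-flat bundle $V$ of rank $r$ and slope $s$.
\begin{itemize}
\item[{\rm(a)}] If $s<0$, then $H^0(V)=H^1(V)=0$.
\item[{\rm(b)}] One has $h^1(V)\leq\kappa r$, and $H^1(V)=0$ if $s>\kappa$.
\item[{\rm(c)}] If $s\geq0$, then $|h^0(V)-r\delta s^2/2|\leq\kappa r(s+1)$.
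\end{itemize}
\end{lemma}

\begin{proof}
We use Nakano's vanishing theorem: if $W$ is Nakano positive, then $H^i(K_X\otimes W)=0$ for $i>0$ \cite[Ch.~III]{Ko}. A bundle whose curvature is a positive $(1,1)$-form times the identity is Nakano positive. Taking $W=V^\vee$ and applying Serre duality gives (a).

Fix a metric on $K_X$ and take $W=V\otimes K_X^{-1}$. This gives an $s_0\geq0$, independent of $V$, such that $H^1(V)=H^2(V)=0$ for $s>s_0$. Since $\ch(V)=re^{sH}$, we have
$$\chi(V)=r\big(\delta s^2/2-sK_X\cdot H/2+\chi(\cO_X)\big),$$
which settles (b) and (c) for $s>s_0$.

For $0\leq s\leq s_0$, choose an integer $a$ and an embedding $K_X\hookrightarrow\cO_X(a)$, so that $h^2(V)\leq h^0(V^\vee(a))$. By Lemma \ref{sections}, applied with a smooth hyperplane section, $h^0(V)/r$ and $h^2(V)/r$ are bounded independently of $V$. So is $\chi(V)/r$, and therefore so is $h^1(V)/r$.
\end{proof}

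\section{A lower bound for the degree}\label{sec:bound}

We now compare the Hilbert function of $R$ with the sections of the symmetric powers of $\cC$.

\begin{set}\label{slopes}
Let $\mu_1\leq\cdots\leq\mu_c$ be the slopes of the Harder--Narasimhan filtration of $\cN$, and write $\underline\mu=(\mu_1,\ldots,\mu_c)$. The corresponding slopes of $\cC$ are $-\mu_1,\ldots,-\mu_c$.
\end{set}

The Euler sequence shows that $\cN(-1)$ is globally generated, hence $\mu_1\geq1$.

\begin{lemma}\label{Phi}
There is a constant $b>0$ such that, for all integers $k\geq0$ and $t$,
$$h^0(S^k\cC(t))\leq\Phi(k,t):=\frac{\delta}{n!}\sum_{\alpha\in\NN^c,\ |\alpha|=k}(t+b-\alpha\cdot\underline\mu)_+^n.$$
\end{lemma}

\begin{proof}
Let $\cG_1,\ldots,\cG_l$ be the Harder--Narasimhan quotients of $\cC$. They are locally free outside a set of codimension at least two. By Theorem \ref{MR}(a), there is a curve $C$ as in Lemma \ref{sections} which avoids this set and on which every $\cG_i$ is semistable. The bundle $S^k\cC(t)|_C$ is filtered with quotients
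$$\big(S^{k_1}\cG_1\otimes\cdots\otimes S^{k_l}\cG_l\big)(t)|_C,\qquad k_1+\cdots+k_l=k,$$
which are semistable by Theorem \ref{MR}(b). The slopes of this filtration are the numbers $t-\alpha\cdot\underline\mu$ with $|\alpha|=k$. Now apply Lemma \ref{sections}.
\end{proof}

\begin{thm}\label{inequality}
With the notation of Setting \ref{slopes}, we have $\delta\geq\mu_1\cdots\mu_c$.
\end{thm}

\begin{proof}
The subspaces $H^0(\cI^k(t))$ of $R_t$ have zero intersection, and their successive quotients embed in $H^0(S^k\cC(t))$. Thus
\begin{equation}\label{count}
\binom{t+N}{N}\leq\sum_{k\geq0}h^0(S^k\cC(t))\leq\sum_{k\geq0}\Phi(k,t).
\end{equation}
Passing from Riemann sums to the integral (\ref{dirichlet}), we find
\begin{equation}\label{limit}
\lim_{t\to\infty}t^{-N}\sum_{k\geq0}\Phi(k,t)=\frac{\delta}{N!\,\mu_1\cdots\mu_c}.
\end{equation}
The left side of (\ref{count}) is asymptotic to $t^N/N!$, and the claim follows.
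\end{proof}

If equality holds, then the estimates in (\ref{count}) are asymptotically exact. In the range where $k/t$ is small, this determines a Chern number of $\cN$.

\begin{prop}\label{segre}
If $n\geq2$ and $\delta=\mu_1\cdots\mu_c$, then
$$\big(c_1(\cN)^2+2\ch_2(\cN)\big)\cdot H^{n-2}=\delta\Big(\sum\mu_i\Big)^2+\delta\sum\mu_i^2.$$
\end{prop}

\begin{proof}
Choose $a>0$ such that $\cC(a)$ is ample. Then $S^k(\cC(a))$ is $0$-regular for $k\gg0$. Applying Serre vanishing to the remaining values of $k$, we find $t_0$ such that $S^k\cC(t)$ has no higher cohomology whenever $k\geq0$ and $t\geq ak+t_0$.

Fix $\varepsilon$ with $0<\varepsilon<\min\{1/a,1/\mu_c\}$. For $t\gg0$ and $0\leq k\leq\varepsilon t$, the difference $\Phi(k,t)-h^0(S^k\cC(t))$ equals
$$Q(k,t):=\frac{\delta}{n!}\sum_{|\alpha|=k}(t+b-\alpha\cdot\underline\mu)^n-\chi(S^k\cC(t)).$$
The identity $\sum_{|\alpha|=k}\prod_i\binom{\alpha_i}{\beta_i}=\binom{k+c-1}{|\beta|+c-1}$ shows that, for variables $z=(z_1,\ldots,z_c)$, the sum below is a polynomial in $k$ of the form
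\begin{equation}\label{powersum}
\frac1{j!}\sum_{|\alpha|=k}(\alpha\cdot z)^j=\frac{h_j(z)}{(c-1+j)!}\,k^{c-1+j}+\text{lower terms}.
\end{equation}
Here $h_j$ is the complete symmetric polynomial of degree $j$. If $\gamma=(\gamma_1,\ldots,\gamma_c)$ are the Chern roots of $\cN$, then Riemann--Roch gives
$$\chi(S^k\cC(t))=\int_X\sum_{|\alpha|=k}e^{tH-\alpha\cdot\gamma}\,\mathrm{td}(X).$$
By (\ref{powersum}), $Q$ is therefore a polynomial of total degree at most $N-1$, whose homogeneous part of degree $N-1$ is
$$Q_{N-1}(k,t)=\sum_{j=0}^n(-1)^j\,\frac{\delta h_j(\underline\mu)-h_j(\gamma)\cdot H^{n-j}}{(c-1+j)!\,(n-j)!}\,k^{c-1+j}t^{n-j}.$$

By (\ref{count}), (\ref{limit}), and the hypothesis, the sum over all $k$ of the nonnegative numbers $\Phi(k,t)-h^0(S^k\cC(t))$ is $o(t^N)$. Hence
$$\int_0^\varepsilon Q_{N-1}(u,1)\,du=\lim_{t\to\infty}t^{-N}\sum_{0\leq k\leq\varepsilon t}Q(k,t)=0.$$
As this holds for all small $\varepsilon$, we have $Q_{N-1}=0$. The term with $j=2$ gives the claim, since $2h_2(z)=(\sum z_i)^2+\sum z_i^2$.
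\end{proof}

The next statement is the usual consequence of Bogomolov's inequality for a bundle that need not be semistable, together with its case of equality.

\begin{prop}\label{structure}
If $n\geq2$, then $2\ch_2(\cN)\cdot H^{n-2}\leq\delta\sum\mu_i^2$. If equality holds and $S$ is a general linear section of $X$ of dimension two, then $\cC|_S$ has a filtration by subbundles with $H$-flat quotients.
\end{prop}

\begin{proof}
Refine the Harder--Narasimhan filtration of $\cC$ to one with stable torsion-free quotients $\cG_i$, say of ranks $r_i$. By Theorem \ref{BogThm}(a) and (\ref{hodge}),
$$2\ch_2(\cG_i)\cdot H^{n-2}=\frac1{r_i}\big(c_1(\cG_i)^2-\Delta(\cG_i)\big)\cdot H^{n-2}\leq\delta r_i\,\mu(\cG_i)^2.$$
Since $\ch_2(\cN)=\ch_2(\cC)=\sum\ch_2(\cG_i)$, adding these gives the inequality.

Suppose that equality holds. Then each $c_1(\cG_i)$ is a multiple of $H$, and $\Delta(\cG_i)\cdot H^{n-2}=0$. Let $T_i$ be the effective cycle of codimension two associated to $\cG_i^{\vee\vee}/\cG_i$, so that
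$$\Delta(\cG_i)=\Delta(\cG_i^{\vee\vee})+2r_iT_i.$$
The sheaf $\cG_i^{\vee\vee}$ is stable, so Theorem \ref{BogThm}(a) forces $T_i=0$ and $\Delta(\cG_i^{\vee\vee})\cdot H^{n-2}=0$. By Theorem \ref{BogThm}(b), $\cG_i^{\vee\vee}$ is an $H$-flat bundle. It agrees with $\cG_i$ outside a closed set of codimension at least three, which a general $S$ avoids.
\end{proof}

\section{The flat case}\label{sec:flat}

In this section we find the equations of a surface whose conormal bundle has the shape described in Proposition \ref{structure}.

\begin{set}\label{flatsetting}
Assume that $n=2$, so that $N=c+2$, and that $\cC$ has a filtration by subbundles with nonzero $H$-flat quotients $V_1,\ldots,V_l$, numbered so that $V_1\subset\cC$.
\end{set}

\begin{thm}\label{flat}
With the assumptions of Setting \ref{flatsetting}, $X$ is a complete intersection.
\end{thm}

We begin by putting the filtration in order.

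\begin{lemma}\label{order}
The filtration may be chosen so that $-1\geq\mu(V_1)\geq\cdots\geq\mu(V_l)$.
\end{lemma}

\begin{proof}
If $\mu(V_i)<\mu(V_{i+1})$, then $H^1(V_{i+1}^\vee\otimes V_i)=0$ by Lemma \ref{uniform}(a). The extension of $V_{i+1}$ by $V_i$ thus splits, and we may interchange the two. After finitely many interchanges the slopes are non-increasing. Finally, $V_1^\vee(-1)$ is a quotient of the globally generated bundle $\cN(-1)$, so $\mu(V_1)\leq-1$.
\end{proof}

We fix such a filtration. The proof of Theorem \ref{flat} uses formal functions along $X$, both in $\PP^N$ and in intermediate subschemes.

\begin{notat}\label{formal}
Let $Y\subset\PP^N$ be a closed subscheme which contains $X$ and is smooth along $X$. Write $X_k^Y$ for the subscheme of $Y$ defined by $\cI^{k+1}\cO_Y$. For a holomorphic vector bundle $W$ on an open neighborhood of $X$ in $\PP^N$, set
$$\Gamma_t(Y,W)=\varprojlim_kH^0\big(X_k^Y,W(t)\big)\qquad\text{and}\qquad\Gamma_*(Y,W)=\bigoplus_{t\in\mathbb Z}\Gamma_t(Y,W).$$
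\end{notat}

\begin{lemma}\label{estimate}
With Notation \ref{formal}, assume that the conormal bundle $\cD$ of $X$ in $Y$ has rank $e\geq1$, and that it has a filtration with $H$-flat quotients and slopes $-\nu_1,\ldots,-\nu_e$, where all $\nu_i\geq1$. Assume also that $W|_X$ is $H$-flat of rank $r$ and slope $s$.
\begin{itemize}
\item[{\rm(a)}] For each $t$ we have $\Gamma_t(Y,W)=H^0(X_k^Y,W(t))$ for $k\gg0$. This space is zero if $t<-s$.
\item[{\rm(b)}] As $t\to\infty$, we have $\sup_kh^1(X_k^Y,W(t))=O(t^{e-1})$.
\item[{\rm(c)}] As $t\to\infty$, we have $\dim\Gamma_t(Y,W)\sim\dfrac{r\delta}{\nu_1\cdots\nu_e}\cdot\dfrac{t^{e+2}}{(e+2)!}$.
\end{itemize}
\end{lemma}

\begin{proof}
The kernel of the restriction of $W(t)$ from $X_k^Y$ to $X_{k-1}^Y$ is $S^k\cD\otimes W(t)|_X$, where $X_{-1}^Y=\emptyset$. This kernel has a filtration with $H$-flat quotients and slopes $s+t-\alpha\cdot\nu$, for $|\alpha|=k$, each occurring $r$ times. These slopes are all negative once $k>s+t$, so Lemma \ref{uniform}(a) proves (a).

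Let $P$ run over all the $H$-flat quotients just described, for all $k\geq0$. By Lemma \ref{uniform},
$$\sum_Ph^1(P)\leq\kappa r\cdot\#\{\alpha\in\NN^e\mid0\leq s+t-\alpha\cdot\nu\leq\kappa\}=O(t^{e-1}).$$
Indeed, there are $O(t^{e-1})$ choices for $\alpha_2,\ldots,\alpha_e$, and then at most $\kappa+1$ choices for $\alpha_1$. This proves (b). Moreover, the long exact sequences give
$$\sum_Ph^0(P)-\sum_Ph^1(P)\leq\dim\Gamma_t(Y,W)\leq\sum_Ph^0(P).$$
By Lemma \ref{uniform}(a) and (c),
$$\sum_Ph^0(P)=\frac{r\delta}2\sum_{\alpha\in\NN^e}(s+t-\alpha\cdot\nu)_+^2+O(t^{e+1}),$$
and (c) follows from (\ref{dirichlet}).
\end{proof}

\subsection{Removing the monodromy}

We first show that the only $H$-flat bundles on $X$ are the obvious ones. Part (a) below is a special case of classical results on formal functions \cite{Ha68,HM}. It comes out of the same argument.

\begin{prop}\label{monodromy}
With the assumptions of Setting \ref{flatsetting}, the following hold.
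\begin{itemize}
\item[{\rm(a)}] The natural map $R\to\Gamma_*(\PP^N,\cO)$ is an isomorphism.
\item[{\rm(b)}] If $V$ is an $H$-flat bundle on $X$ of rank $r\geq1$ and slope $s$, then $s\in\mathbb Z$ and $V\cong\cO_X(s)^r$.
\end{itemize}
\end{prop}

\begin{proof}
Let $V$ be as in (b). We begin by extending $V$ to a neighborhood of $X$. Let $p\colon\CC^{N+1}\setminus\{0\}\to\PP^N$ be the projection, let $X^*=p^{-1}(X)$, and let $E=\sum x_j\,\partial/\partial x_j$ be the Euler vector field. If $h$ is an $H$-flat metric on $V$, then the metric $|x|^{2s}p^*h$ on $p^*V$ has curvature zero. Its Chern connection $\nabla$ is the pullback of that of $h$ plus $s\,\partial\log|x|^2$. Hence the sections of $p^*V$ pulled back from $V$ are exactly those with $\nabla_E\sigma=s\sigma$. In particular, the local system $\LL$ of horizontal sections has scalar monodromy $e^{-2\pi is}$ around the fibers of $p$.

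Let $U$ be a tubular neighborhood of $X$ in $\PP^N$. The inclusion $X^*\subset p^{-1}(U)$ is a homotopy equivalence, so $\LL$ extends to $p^{-1}(U)$, with the same monodromy around every fiber. Let $W$ be the sheaf on $U$ whose sections over $U'\subset U$ are the holomorphic sections $\sigma$ of $\LL\otimes_\CC\cO$ over $p^{-1}(U')$ with $\nabla_E\sigma=s\sigma$. Suppose that $U'$ is a small ball on which $x_j\neq0$, and that $v_1,\ldots,v_r$ is a basis of multivalued horizontal sections over $p^{-1}(U')$. Then $x_j^sv_1,\ldots,x_j^sv_r$ are single-valued and form a frame of $W$. Thus $W$ is a vector bundle with $W|_X=V$. The sections of $W(t)$ are described in the same way, by the equation $\nabla_E\sigma=(s+t)\sigma$.

The operators $\partial_j=\nabla_{\partial/\partial x_j}$ commute with each other, and they map $\cI^{k+1}W(t)$ into $\cI^kW(t-1)$. Therefore $M=\Gamma_*(\PP^N,W)$ is a graded module over the Weyl algebra $R\langle\partial_0,\ldots,\partial_N\rangle$, and $\sum x_j\partial_j$ acts on $M_t$ as multiplication by $s+t$. By Lemma \ref{estimate}(a), the $\partial_j$ act locally nilpotently. Put $K=\bigcap_j\ker\partial_j$. It is standard that the multiplication map
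\begin{equation}\label{weyl}
R\otimes_\CC K\longrightarrow M
\end{equation}
is then bijective. Indeed, the operator $\Pi=\sum_\beta(-1)^{|\beta|}x^\beta\partial^\beta/\beta!$ takes values in $K$, and $u=\sum_\beta x^\beta\,\Pi(\partial^\beta u)/\beta!$ for all $u\in M$. This gives surjectivity. Injectivity follows by applying $\partial^\beta$ to a relation, where $x^\beta$ is a monomial of largest degree occurring in it.

Since $\sum x_j\partial_j$ annihilates $K$, we have $K_t=0$ unless $t=-s$. Let $-\nu_1,\ldots,-\nu_c$ be the slopes of our filtration of $\cC$. Comparing (\ref{weyl}) with Lemma \ref{estimate}(c) yields
\begin{equation}\label{dimK}
\dim K=\frac{r\delta}{\nu_1\cdots\nu_c}.
\end{equation}
In particular $K\neq0$, so $s$ is an integer. Write an element of $K$ in a horizontal frame near a point of $X^*$. The Taylor series of its coefficients have all partial derivatives zero, so these coefficients are constant. Thus $K$ embeds in $H^0(X^*,\LL)$.

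For $V=\cO_X$ we have $W=\cO_U$ and $K=\CC\cdot1$. Hence (\ref{weyl}) proves (a), and (\ref{dimK}) shows that $\delta=\nu_1\cdots\nu_c$. For arbitrary $V$, it then follows from (\ref{dimK}) that $\dim K=r$. So $\LL$ has a global basis. Its elements satisfy $\nabla_E\sigma=0$, hence they form a global frame of $V(-s)$.
\end{proof}

\subsection{Successive approximations of the coordinate ring}

By Lemma \ref{order} and Proposition \ref{monodromy}(b), there are integers $1\leq d_1\leq\cdots\leq d_c$ and a filtration
\begin{equation}\label{flag}
0=\cC_0\subset\cC_1\subset\cdots\subset\cC_c=\cC\qquad\text{with}\qquad\cC_j/\cC_{j-1}\cong\cO_X(-d_j).
\end{equation}
We now realize its steps by equations of $X$.

\begin{prop}\label{induction}
For each $0\leq j\leq c$, there is a regular sequence of forms $f_1,\ldots,f_j\in I$ of degrees $d_1,\ldots,d_j$ such that, with $A_j=R/(f_1,\ldots,f_j)$ and $Y_j=\mathrm{Proj}(A_j)$, the following hold.
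\begin{itemize}
\item[{\rm(a)}] The classes of $f_1,\ldots,f_j$ define an isomorphism $\bigoplus_{i\leq j}\cO_X(-d_i)\to\cC_j$.
\item[{\rm(b)}] The natural map $A_j\to B_j:=\Gamma_*(Y_j,\cO)$ is an isomorphism.
\end{itemize}
\end{prop}

\begin{proof}
We first record two consequences of (a). The scheme $Y_j$ is smooth along $X$, and the conormal bundle of $X$ in $Y_j$ is $\cC/\cC_j$. Moreover, $B_j$ is a domain. Indeed, a nonzero element of degree $t$ has a nonzero initial form in $H^0(S^k(\cC/\cC_j)(t))$ for some $k$, and a product of such forms is nonzero because $X$ is integral.

We proceed by induction on $j$, the case $j=0$ being Proposition \ref{monodromy}(a). Assume the claim for some $j<c$, and write $\cD=\cC/\cC_j$, $d=d_{j+1}$, and $X_k=X_k^{Y_j}$.

The inclusion $\cO_X(-d)\cong\cC_{j+1}/\cC_j\subset\cD$ is a section
$$u\in H^0(\cD(d))\subset H^0(X_1,\cO(d)).$$
For $k\geq2$, the bundle $S^k\cD(d)$ is filtered by line bundles $\cO_X(t)$ with $t\leq d-kd<0$, so $H^1(S^k\cD(d))=0$. Hence $u$ lifts successively to every $X_k$, and we obtain an element of degree $d$ in $B_j=A_j$. Let $f_{j+1}\in R_d$ represent it. Then $f_{j+1}\in I$ and its class in $\cD(d)$ is $u$, so (a) holds for $j+1$. Since $f_{j+1}$ is nonzero in the domain $A_j$, the sequence $f_1,\ldots,f_{j+1}$ is regular. Thus $A:=A_{j+1}$ is Cohen--Macaulay of dimension $c-j+2$.

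It remains to prove (b) for $j+1$. Near each point of $X$, the equation $f_{j+1}$ is part of a system of local coordinates on $Y_j$ in which $X$ is a coordinate subspace. We therefore have exact sequences
$$0\longrightarrow\cO_{X_{k-1}}(t-d)\xrightarrow{\ f_{j+1}\ }\cO_{X_k}(t)\longrightarrow\cO_{X_k^{Y_{j+1}}}(t)\longrightarrow0.$$
For fixed $t$ and $k\gg0$, Lemma \ref{estimate}(a) turns their cohomology sequences into
$$0\longrightarrow[B_j]_{t-d}\xrightarrow{\ f_{j+1}\ }[B_j]_t\longrightarrow[B_{j+1}]_t\longrightarrow H^1(X_{k-1},\cO(t-d)).$$
(If $j+1=c$, then $X_k^{Y_{j+1}}=X$ for all $k$, and the third term needs no appeal to the lemma.) As $B_j=A_j$, we see that $A$ is a subring of $B_{j+1}$. By Lemma \ref{estimate}(b) with $e=c-j$, we also have
\begin{equation}\label{coker}
\dim_\CC[B_{j+1}/A]_t=O(t^{c-j-1}).
\end{equation}

Suppose that $g\in B_{j+1}\setminus A$ is homogeneous, and consider the proper ideal $\mathfrak a=A:_Ag$. Up to a shift in degree, $A/\mathfrak a$ embeds in $B_{j+1}/A$. Hence (\ref{coker}) gives
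$$\dim A/\mathfrak a\leq c-j=\dim A-2.$$
Since $A$ is Cohen--Macaulay, $\mathfrak a$ contains an $A$-regular sequence $a_1,a_2$. The relation $a_2(a_1g)=a_1(a_2g)$ in $A$ shows that $a_1g\in a_1A$. As $B_{j+1}$ is a domain, it follows that $g\in A$, which is a contradiction. Thus $A=B_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Take $j=c$ in Proposition \ref{induction}. Then $B_c=\bigoplus_tH^0(\cO_X(t))$, so the kernel of $R\to B_c$ is $I$. By part (b), this kernel is $(f_1,\ldots,f_c)$.
\end{proof}

\section{Criteria for complete intersections}\label{sec:criteria}

We now return to arbitrary dimension $n\geq2$. The passage from a surface section to $X$ is well known.

\begin{lemma}\label{lift}
If a general linear section of $X$ of dimension two is a complete intersection, then so is $X$.
\end{lemma}

\begin{proof}
By induction, we may assume that $n\geq3$ and that a smooth hyperplane section $X'=X\cap V(x_0)$ is a complete intersection in $\PP^{N-1}$. Then $H^1(\cI_{X'}(t))=0$ for all $t$, so the maps $H^1(\cI(t-1))\to H^1(\cI(t))$ are surjective. Since $H^1(\cI(t))=0$ for $t\leq0$, it vanishes for all $t$. Hence $I/x_0I$ is the ideal of $X'$, and $I$ has $c$ generators by Nakayama's lemma.
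\end{proof}

\begin{thm}\label{main}
Let $n\geq2$. With the notation of Setting \ref{slopes}, the following are equivalent.
\begin{itemize}
\item[{\rm(a)}] $X$ is a complete intersection.
\item[{\rm(b)}] $\delta=\mu_1\cdots\mu_c$.
\item[{\rm(c)}] $2\ch_2(\cN)\cdot H^{n-2}=\delta\sum\mu_i^2$.
\end{itemize}
In this case, $\mu_1,\ldots,\mu_c$ are the degrees of the equations of $X$.
\end{thm}

\begin{proof}
If $X$ is a complete intersection with degrees $d_1\leq\cdots\leq d_c$, then $\cN\cong\bigoplus\cO_X(d_i)$. Thus $\mu_i=d_i$, and (b) holds.

Assume (b). By (\ref{hodge}) and Proposition \ref{structure}, we have
$$c_1(\cN)^2\cdot H^{n-2}\leq\delta\Big(\sum\mu_i\Big)^2\qquad\text{and}\qquad2\ch_2(\cN)\cdot H^{n-2}\leq\delta\sum\mu_i^2.$$
The sum of these two inequalities is an equality by Proposition \ref{segre}, so (c) holds.

Assume (c), and let $S$ be a general linear section of dimension two. It is a smooth connected surface in $\PP^{c+2}$ with conormal bundle $\cC|_S$, and it satisfies Setting \ref{flatsetting} by Proposition \ref{structure}. Now Theorem \ref{flat} and Lemma \ref{lift} give (a).
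\end{proof}

For a semistable normal bundle, this amounts to a sharp bound on the sectional genus.

\begin{cor}
If $n\geq2$ and $\cN$ is semistable, then
$$K_X\cdot H^{n-1}\leq\delta\big(c\,\delta^{1/c}-N-1\big).$$
Equality holds if and only if $X$ is a complete intersection of hypersurfaces of a single degree.
\end{cor}

\begin{proof}
Since $c_1(\cN)=K_X+(N+1)H$, every $\mu_i$ equals $\big(K_X\cdot H^{n-1}+(N+1)\delta\big)/(c\delta)$. Apply Theorems \ref{inequality} and \ref{main}.
\end{proof}

\begin{cor}
If $n\geq2$, $X$ has Picard number one, and $\cN$ is an iterated extension of line bundles, then $X$ is a complete intersection.
\end{cor}

\begin{proof}
Every line bundle on $X$ is $H$-flat. Apply Theorem \ref{flat} to a general surface section, and then Lemma \ref{lift}.
\end{proof}

\subsection{Equality in Bogomolov's inequality}

The condition $\Delta\cdot H^{n-2}=0$ does not by itself relate the first Chern class of a bundle to $H$. For the normal bundle, such a relation is imposed by the second infinitesimal neighborhood. The last paragraph of the next proof is an argument of Ellingsrud, Gruson, Peskine, and Str\o mme \cite{EGPS}.

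\begin{prop}\label{proportional}
Let $n\geq2$ and suppose that $\cC=\cF_1\oplus\cdots\oplus\cF_l$, where each $\cF_i$ is projectively flat of rank $r_i\geq1$. Then each $c_1(\cF_i)$ is a multiple of $H$ in $H^2(X,\RR)$.
\end{prop}

\begin{proof}
Let $X_1\subset\PP^N$ be the subscheme defined by $\cI^2$. We first show that $\det\cF_i$ extends to $X_1$.

Cover $X$ by Stein open sets $U_\alpha$ on which the $\cF_i$ have frames with transition matrices $h_{i,\alpha\beta}M_{i,\alpha\beta}$, where $h_{i,\alpha\beta}$ is a holomorphic unit and $M_{i,\alpha\beta}\in\mathrm{SL}_{r_i}(\CC)$ is locally constant. Lift these frames to a column $f_\alpha$ of $c$ sections of the $\cO_{X_1}$-module $\cI/\cI^3$. Lift each $h_{i,\alpha\beta}$ to a unit $\tilde h_{i,\alpha\beta}$ of $\cO_{X_1}$, and let $g_{\alpha\beta}$ be the block diagonal matrix with blocks $\tilde h_{i,\alpha\beta}M_{i,\alpha\beta}$. Then
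$$f_\alpha=g_{\alpha\beta}f_\beta+q_{\alpha\beta}\qquad\text{and}\qquad g_{\alpha\beta}g_{\beta\gamma}=(1+b_{\alpha\beta\gamma})g_{\alpha\gamma}.$$
Here $q_{\alpha\beta}$ has entries in $\cI^2/\cI^3=S^2\cC$. The matrix $b_{\alpha\beta\gamma}$ is block diagonal, and its $i$-th block is a scalar $b_{i,\alpha\beta\gamma}\in\cC$ times the identity. Substituting the first equation into itself gives
\begin{equation}\label{cocycle}
b_{\alpha\beta\gamma}f_\alpha=q_{\alpha\gamma}-q_{\alpha\beta}-g_{\alpha\beta}q_{\beta\gamma}.
\end{equation}
Let $\varphi_{\alpha\beta}\colon\cC\to S^2\cC$ be the map over $U_\alpha\cap U_\beta$ sending the frame $f_\alpha$ to $q_{\alpha\beta}$. Consider the homomorphism
$$m\colon\cC^{\oplus l}\longrightarrow\mathcal Hom(\cC,S^2\cC)$$
sending $(b_1,\ldots,b_l)$ to the map which is multiplication by $b_i$ on $\cF_i$. Then (\ref{cocycle}) reads $m(b_{\alpha\beta\gamma})=\varphi_{\alpha\gamma}-\varphi_{\alpha\beta}-\varphi_{\beta\gamma}$.

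We claim that $m$ has a left inverse. Choose a local frame $e_1,\ldots,e_c$ of $\cC$ compatible with the decomposition, and define
$$\rho_i(\varphi)=\sum_{e_j\in\cF_i}\frac{\partial\varphi(e_j)}{\partial e_j}\in\cC.$$
This contraction is independent of the frame. One has $\rho_i(m(b_1,\ldots,b_l))=(r_i+\pi_i)(b_i)$, where $\pi_i$ is the projection onto $\cF_i$. Since $r_i+\pi_i$ is an automorphism of $\cC$, the claim follows.

Consequently $b_{i,\alpha\beta\gamma}=u_{i,\alpha\beta}+u_{i,\beta\gamma}-u_{i,\alpha\gamma}$ for some sections $u_{i,\alpha\beta}$ of $\cC$. Replacing $\tilde h_{i,\alpha\beta}$ by $(1-u_{i,\alpha\beta})\tilde h_{i,\alpha\beta}$, we may assume that the $g_{\alpha\beta}$ form a cocycle. The determinants of their $i$-th blocks then define a line bundle on $X_1$ extending $\det\cF_i$.

Applying $d\log$ to its transition functions gives a class in $H^1(\Omega_{\PP^N}|_X)$. Up to the usual constant, the image of this class in $H^1(\Omega_X)$ is $c_1(\cF_i)$. Since $H^1(\cO_X(-1))=0$ by Kodaira vanishing, the Euler sequence shows that $H^1(\Omega_{\PP^N}|_X)$ has dimension at most one. Its image contains $H$, and is therefore spanned by $H$.
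\end{proof}

\begin{thm}\label{bogomolov}
Let $n\geq2$ and suppose that $\cN=\cN_1\oplus\cdots\oplus\cN_l$, where each $\cN_i$ is semistable with $\Delta(\cN_i)\cdot H^{n-2}=0$. Then $X$ is a complete intersection. If $l=1$, its equations all have the same degree.
\end{thm}

\begin{proof}
By Theorem \ref{BogThm}(c), the bundles $\cN_i^\vee$ are projectively flat. By Proposition \ref{proportional}, we thus have $c_1(\cN_i)=r_i\mu(\cN_i)H$, where $r_i=\rank\cN_i$. Hence
$$2\ch_2(\cN)\cdot H^{n-2}=\sum_i\frac1{r_i}\,c_1(\cN_i)^2\cdot H^{n-2}=\delta\sum_ir_i\,\mu(\cN_i)^2.$$
The Harder--Narasimhan slopes of $\cN$ are the numbers $\mu(\cN_i)$, taken $r_i$ times each. So condition (c) of Theorem \ref{main} holds, and both statements follow.
\end{proof}

\section{Examples and Further Questions}\label{sec:examples}

We end with some examples illustrating the bound and the role of the hypotheses. First, a variety that is not a complete intersection can come close to equality in Theorem \ref{A}.

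\begin{ex}\label{segreex}
The Segre variety $\PP^1\times\PP^2\subset\PP^5$ has normal bundle $T_{\PP^1}\boxtimes T_{\PP^2}$, and the Veronese surface $\PP^2\subset\PP^5$ has normal bundle $S^2T_{\PP^2}$. Both are irreducible homogeneous bundles. They are therefore semistable, as the Harder--Narasimhan filtration is invariant. Their slopes are $5/3$ and $3/2$, so Theorem \ref{inequality} reads $3>25/9$ and $4>27/8$, respectively.
\end{ex}

The next two examples show that Theorem \ref{B} fails for curves, and that its hypothesis is needed on every summand.

\begin{ex}
The twisted cubic in $\PP^3$ has normal bundle $\cO_{\PP^1}(5)^2$. This bundle is semistable and $H$-flat of slope $5/3$, but the curve is not a complete intersection. The proof of Theorem \ref{flat} breaks down at Lemma \ref{uniform}(a), since bundles of negative slope on a curve can have nonzero $H^1$.
\end{ex}

\begin{ex}
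Let $X$ be the intersection of $Z=\PP^1\times\PP^2\subset\PP^5$ with a general hypersurface of degree $d\geq2$. Then $\cN\cong\cO_X(d)\oplus\cN_Z|_X$ has a summand with $\Delta=0$. However, the ideal of $X$ has height three and four minimal generators.
\end{ex}

The twisted cubic satisfies the strict inequality $3>25/9$, so it does not decide whether the degree criterion extends to dimension one.

\begin{quest}
If $X$ is a smooth curve with $\deg X=\mu_1\cdots\mu_c$, must $X$ be a complete intersection?
\end{quest}

In view of Example \ref{segreex}, one may also ask how small the defect can be.

\begin{quest}
Is there a constant $\varepsilon>0$, depending only on $c$, such that $\deg X\geq\mu_1\cdots\mu_c+\varepsilon$ whenever $\dim X\geq2$ and $X$ is not a complete intersection?
\end{quest}

Finally, our arguments use characteristic zero in Bogomolov's inequality, in the vanishing theorems, and in (\ref{weyl}).

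\begin{quest}
Does Theorem \ref{A} hold in positive characteristic, if the $\mu_i$ are replaced by the limits of the normalized slopes of the Frobenius pullbacks of $\cN$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{Ba} L.~B\u{a}descu, \textit{On the normal bundle of submanifolds of $\PP^n$}, Proc. Amer. Math. Soc. \textbf{136} (2008), 1505--1513.

\bibitem{BS} S.~Bando and Y.-T.~Siu, \textit{Stable sheaves and Einstein--Hermitian metrics}, in: Geometry and Analysis on Complex Manifolds, World Scientific, 1994, 39--50.

\bibitem{BP} B.~Basili and C.~Peskine, \textit{D\'ecomposition du fibr\'e normal des surfaces lisses de $\PP_4$ et structures doubles sur les solides de $\PP_5$}, Duke Math. J. \textbf{69} (1993), 87--95.

\bibitem{Bo} J.-B.~Bost, \textit{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93} (2001), 161--221.

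\bibitem{CPW} A.~Costantini, E.~F.~Price III, and M.~Weaver, \textit{On Rees algebras of ideals and modules with weak residual conditions}, arXiv preprint, 2024.

\bibitem{EGPS} G.~Ellingsrud, L.~Gruson, C.~Peskine, and S.~A.~Str\o mme, \textit{On the normal bundle of curves on smooth projective surfaces}, Invent. Math. \textbf{80} (1985), 181--184.

\bibitem{Fa} G.~Faltings, \textit{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. \textbf{62} (1981), 393--401.

\bibitem{Fe} D.~Ferrand, \textit{Suite r\'eguli\`ere et intersection compl\`ete}, C. R. Acad. Sci. Paris S\'er. A \textbf{264} (1967), 427--428.

\bibitem{GKP} D.~Greb, S.~Kebekus, and T.~Peternell, \textit{Projective flatness over klt spaces and uniformisation of varieties with nef anti-canonical divisor}, J. Algebraic Geom. \textbf{31} (2022), 467--496.

\bibitem{Ha68} R.~Hartshorne, \textit{Cohomological dimension of algebraic varieties}, Ann. of Math. (2) \textbf{88} (1968), 403--450.

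\bibitem{Ha74} R.~Hartshorne, \textit{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

\bibitem{HM} H.~Hironaka and H.~Matsumura, \textit{Formal functions and formal embeddings}, J. Math. Soc. Japan \textbf{20} (1968), 52--82.

\bibitem{HL} D.~Huybrechts and M.~Lehn, \textit{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{JR} P.~Jahnke and I.~Radloff, \textit{Semistability of restricted tangent bundles and a question of I.~Biswas}, Internat. J. Math. \textbf{24} (2013).

\bibitem{Ko} S.~Kobayashi, \textit{Differential Geometry of Complex Vector Bundles}, Princeton University Press, 1987.

\bibitem{Ma} J.~Madsen, \textit{Equations of Rees algebras of ideals in two variables}, arXiv preprint, 2015.

\bibitem{Si} C.~Simpson, \textit{Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{75} (1992), 5--95.

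\bibitem{Va} W.~V.~Vasconcelos, \textit{Ideals generated by $R$-sequences}, J. Algebra \textbf{6} (1967), 309--316.

\end{thebibliography}

\end{document}
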